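\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nash}{\mathcal N}
\newcommand{\hM}{\widehat M}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\rem}{\mathrm{Rm}}

\begin{document}
\title{Ricci flow on manifolds that dominate a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-manifold with a map of nonzero degree to $T^n$. We show that an immortal Ricci flow on $M$ either converges exponentially fast to a flat metric, or has volume that grows at least linearly in time. Nothing is assumed about curvature, diameter or symmetry, and the linear rate is sharp. As an application, every immortal warped product Ricci flow on $T^3\times S^1$ converges to a flat metric.
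\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

A basic test of whether the Ricci flow finds the natural geometry of a manifold is whether it makes a torus flat. Since a flat metric does not expand, such a flow has to collapse at the parabolic scale $\sqrt t$, and this is the source of the difficulty. We first recall what is known. A Ricci flow is called immortal if it is defined for all $t\ge0$.

Hamilton proved that every Ricci flow on $T^2$ converges to a flat metric \cite{Ha0}. On $T^3$, convergence was shown for certain $T^2$-invariant metrics by Carfora-Isenberg-Jackson \cite{CIJ} and Hamilton \cite[Section 11]{Ha}. Lott and Sesum proved it for all $T^2$-invariant metrics and for all warped products over $T^2$ \cite{LS}. Their method was to establish the bounds $|\rem|=O(t^{-1})$ and $\diam=O(\sqrt t)$, and then to apply \cite{L}.

Bamler later proved the curvature bound for all immortal Ricci flows on closed three-manifolds \cite{B0}. Building on this and on \cite{L,LS}, Lott recently showed that every immortal Ricci flow on $T^3$ converges to a flat metric \cite{L2}. The proof of Bamler's curvature bound rests on Perelman's work and on three-dimensional topology. In higher dimensions no such bound is available.

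In this paper we treat all dimensions $n\ge3$. Throughout, $M$ is a closed connected oriented $n$-manifold, $g(\cdot)$ is a Ricci flow on $M$ with maximal interval of existence $[0,T)$, and
\[
f:M\longrightarrow T^n=\R^n/\Z^n
\]
is a smooth map of nonzero degree. We assume that $f$ is surjective on $\pi_1$ and is $1$-Lipschitz with respect to $g(0)$. These conditions can always be arranged, by lifting $f$ to a finite cover of the torus and rescaling the flow.

Let $\alpha_1,\ldots,\alpha_n\in H^1(M;\Z)$ be the pullbacks of the standard generators. Let $V(t)$ be the volume of $(M,g(t))$, and let $A_j(t)$ be the infimal volume of a hypersurface dual to $\alpha_j$. We will see that $1\le A_j(t)\le V(t)$.

\begin{thm} \label{thm1.1}
There is some $\epsilon=\epsilon(n)>0$ so that one of the following holds.
\begin{enumerate}
\item[(i)] The flow is immortal, $M$ is diffeomorphic to $T^n$, and $g(t)$ converges exponentially fast to a flat metric.
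\item[(ii)] For all $t\in[0,T/2)$, we have
\begin{equation} \label{1.1}
V(t)\ \ge\ \max_j A_j(t)\ \ge\ \epsilon t.
\end{equation}
\end{enumerate}
\end{thm}

Thus the volume of an immortal flow on $M$ is either bounded or grows at least linearly. If $\overline R(t)$ denotes the average scalar curvature then $\frac{d}{dt}\ln V=-\overline R$, so we obtain the following.

\begin{cor} \label{cor1.2}
If $g(\cdot)$ is immortal and $\liminf_{t\to\infty}t\,\overline R(t)>-1$ then $M$ is a torus and $g(t)$ converges exponentially fast to a flat metric.
\end{cor}

\begin{remark}
The product of a closed hyperbolic surface and a flat $T^{n-2}$ has a degree-one map to $T^n$. Its Ricci flow has linear volume growth, and $t\overline R(t)\to-1$. Hence the power of $t$ in (\ref{1.1}) and the constant in Corollary \ref{cor1.2} are optimal. The topological hypothesis cannot be dropped, since the volume of a Sol manifold grows like $\sqrt t$.
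\end{remark}

\begin{remark}
Theorem \ref{thm1.1} is also a criterion for long-time existence: if (\ref{1.1}) fails at a single time $t<T/2$ then no singularity ever forms. For example, suppose that $g(0)$ has scalar curvature at least $-\epsilon/(3V(0))$. Then $V(t)\le eV(0)$ for $t\le3V(0)/\epsilon$. So the flow either becomes singular by time $6V(0)/\epsilon$, or exists forever and becomes flat.
\end{remark}

The reason for including $A_j$ in Theorem \ref{thm1.1} is that areas can sometimes be estimated when the volume cannot. This gives our second result.

\begin{thm} \label{thm1.5}
Let $g(\cdot)$ be an immortal Ricci flow on $T^3\times T^k$ with initial metric
\begin{equation} \label{1.2}
g(0)=h+\sum_{a=1}^k e^{2u_a}\,d\theta_a^2,
\end{equation}
where $h$ is any Riemannian metric on $T^3$ and $u=(u_1,\ldots,u_k):T^3\to\R^k$ is smooth. If $k\ge2$, assume that the image of $u$ lies in an open ball of radius one. Then $g(t)$ converges exponentially fast to a flat metric.
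\end{thm}

\begin{remark}
The case $k=1$ has no restriction on $h$ or $u$. It is the four-dimensional analog of \cite[Theorem 1.1.(iii)]{LS}. Immortality now has to be assumed, because the base can develop neckpinches. The case $k=0$ is Lott's theorem on $T^3$ \cite{L2}. Our proof of it uses neither Ricci flow with surgery nor the long-time results of \cite{B0,L}.
\end{remark}

\begin{remark}
We do not settle whether alternative (ii) can hold for an immortal flow on $T^n$ itself, when $n\ge4$. An Einstein metric of negative scalar curvature on $T^n$ would give an example. For $n\ge5$, to our knowledge, it is not known whether one exists.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1.1} takes place on the $\Z^n$-cover of $M$. Suppose that (\ref{1.1}) fails. An argument with minimal hypersurfaces, adapted from Guth \cite{Gu}, gives a noncollapsed point whose orbit is nearly dense in $n-1$ directions at scale $\sqrt t$. By Bamler's partial regularity theory \cite{B2}, which is our main analytic input, the set of high curvature has dimension at most $n-2$. It therefore cannot contain such an orbit. In this way a curvature bound spreads from one point over an entire time slice. The constants do not deteriorate along the way, because the limit spaces have cohomogeneity one and are controlled by their scalar curvature.

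As explained in \cite{L2}, a main obstacle to convergence is that errors from an approximate symmetry can accumulate over time. We avoid this by following finitely many fixed deck transformations. Their displacements obey a differential inequality whose error term is integrable in time.
\end{remark}

The paper is organized as follows. Section \ref{sec2} contains estimates on the $\Z^n$-cover, and Section \ref{sec3} identifies the limit spaces. We prove Theorem \ref{thm1.1} in Section \ref{sec4} and Theorem \ref{thm1.5} in Section \ref{sec5}.

We write $\Box=\partial_t-\triangle$. The letters $c$ and $C$ denote positive constants that may change from line to line and may always depend on $n$.

\section{Estimates on the abelian cover} \label{sec2}

Subsection \ref{subsec2.1} gives some consequences of the maximum principle, and Subsection \ref{subsec2.2} lists the results of Bamler that we use. In Subsections \ref{subsec2.3} and \ref{subsec2.4} we relate the orbits of the deck group to curvature and to area. In Subsection \ref{subsec2.5} we find the point at which the proof of Theorem \ref{thm1.1} starts.

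\subsection{{\it A priori} bounds} \label{subsec2.1}

Let $\hM$ be the connected $\Z^n$-cover of $M$ determined by $f$, with the pullback flow. We write $B(q,t,r)$ for a time-$t$ ball. For $\gamma\in\Z^n$ and $q\in\hM$, put
\[
\ell_\gamma(q,t)=d_t(q,\gamma q),\qquad
\Gamma(q,t,r)=\{\gamma\in\Z^n:\ell_\gamma(q,t)\le r\}.
\]
The displacement $\ell_\gamma$ is even and subadditive in $\gamma$, and $2$-Lipschitz in $q$. It descends to $M$ because $\Z^n$ is abelian. The \emph{rank} of a subset of $\Z^n$ is the dimension of its real span.

The maximum principle gives
\begin{equation} \label{2.1}
R\ge-\frac{n}{2t}.
\end{equation}
Let $x:\hM\times[0,T)\to\R^n$ be the equivariant solution of $\Box x=0$ whose initial value is a lift of $f$. Any solution of $\Box\phi=0$ satisfies
\begin{equation} \label{2.2}
\Box|\nabla\phi|^2=-2|\nabla^2\phi|^2.
\end{equation}
Hence $x(\cdot,t)$ remains $1$-Lipschitz and, as in \cite{IK},
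\begin{equation} \label{2.3}
\ell_\gamma(q,t)\ge|\gamma|.
\end{equation}

By mollification and the coarea formula, $A_j(t)$ is the infimum of $\int_M|\beta|\,dV_{g(t)}$ over the closed $1$-forms $\beta$ in the class $\alpha_j$. It is also the infimal mass of an integral cycle dual to $\alpha_j$, and it is approached by regular level sets of maps $M\to\R/\Z$. Taking $\beta=dx^j$ gives $A_j\le V$. Wedging $\beta$ with the other $dx^i$ and using $|\deg f|\ge1$ gives $A_j\ge1$.

If a primitive of $\beta$ on $\hM$ evolves by the heat equation then $\Box|\beta|\le0$ weakly, by (\ref{2.2}). Together with (\ref{2.1}), this shows that
\begin{equation} \label{2.4}
t^{-n/2}A_j(t)\ \text{ is nonincreasing in } t.
\end{equation}

\subsection{Entropy and partial regularity} \label{subsec2.2}

In this subsection the flow is any Ricci flow on a closed $n$-manifold, defined on $[0,T)$. Let $\nu_{q,t;s}$ be the conjugate heat kernel measure at time $s$, based at $(q,t)$. Let $\Nash_{q,t}(\tau)$ be the pointed Nash entropy, which is nonpositive and nonincreasing in $\tau$ \cite[Proposition 5.2]{B1}. Let $W^s$ be the $1$-Wasserstein distance for $g(s)$. The curvature radius $\rho(q,t)$ is the supremum of the numbers $r$ such that
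\[
|\rem|\le r^{-2}\quad\text{on}\quad B(q,t,r)\times\big([t-r^2,t+r^2]\cap[0,T)\big).
\]
Put $H_n=\frac{(n-1)\pi^2}{2}+4$ and
\[
P(q,t,r)=\{(y,s)\ :\ t-r^2\le s\le t,\ \ W^s(\delta_y,\nu_{q,t;s})<r\}.
\]
The following statements hold when $0<r^2\le t/2$. The lower scalar curvature bound that they require is supplied by (\ref{2.1}).

\begin{enumerate}
\item[(B1)] For $D\ge1$, we have $\vol B(q,t,Dr)\le C(D)\,e^{\Nash_{q,t}(r^2)}r^n$ \cite[Theorem 8.1]{B1}.
\item[(B2)] If $r\le\rho(q,t)$ then $\vol B(q,t,r)\ge c\,e^{\Nash_{q,t}(r^2)}r^n$, and $W^s(\delta_q,\nu_{q,t;s})\le Cr$ for $s\in[t-r^2,t]$ \cite[Theorem 6.1 and Proposition 9.5]{B1}.
\item[(B3)] The $W^s$-distance between two conjugate heat kernel measures is nondecreasing in $s$. In particular, $W^s(\nu_{q,t;s},\nu_{q',t;s})\le d_t(q,q')$ \cite[Lemma 2.7]{B1}.
\item[(B4)] For $s=t-r^2$ there is a point $z$ with $W^s(\delta_z,\nu_{q,t;s})\le\sqrt{H_n}\,r$ and $\vol B(z,s,\sqrt{2H_n}\,r)\ge c\,e^{\Nash_{q,t}(r^2)}r^n$ \cite[Proposition 3.12 and Theorem 6.2]{B1}.
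\item[(B5)] If $\Nash_{q,t}(r^2)\ge-Y$ then
\[
\iint_{P(q,t,r)}\rho^{-7/2}\,dV_{g(s)}\,ds\le C(Y)\,r^{n-3/2}.
\]
\end{enumerate}
Statement (B5) is a case of the $L^p$-curvature bound \cite[Theorem 2.28]{B2}. That bound allows any exponent less than $4$ in place of $7/2$, and is stated on the $P^*$-parabolic ball of radius $r$, which contains $P(q,t,r)$ by (B3).

We apply these results to the finite covers $M_k=\hM/k\Z^n$. By (\ref{2.3}), the projection $\hM\to M_k$ is an isometry on each ball of radius $k/4$, at each time. Estimates on bounded regions of $\hM$ can therefore be proved on $M_k$, with $k$ large.

\subsection{Orbits and curvature} \label{subsec2.3}

Let $D\ge1$. We say that $(q,t)\in\hM\times(0,T)$ is \emph{$D$-noncollapsed} if
\[
\vol B(q,t,D\sqrt t)\ge D^{-1}t^{n/2},
\]
and \emph{$D$-regular} if in addition $\rho(q,t)\ge D^{-1}\sqrt t$. Both conditions become weaker as $D$ increases.

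For $S\subset\Z^n$, let $NS$ denote the $N$-fold sumset $S+\cdots+S$. We need a simple inequality of Freiman type; see \cite{MR} for sharper ones.

\begin{lem} \label{lem2.1}
If $S\subset\Z^n$ is finite, contains $0$ and has rank $e\ge1$ then $|NS|\ge\frac{1}{e+1}\binom{N-1}{e}|S|$.
\end{lem}
\begin{proof}
Triangulate the convex hull of $S$ with vertex set exactly $S$. There are at least $|S|/(e+1)$ simplices of dimension $e$. If $\Delta$ is one of them, with vertices $s_0,\ldots,s_e$, then the sums $\sum N_as_a$ with positive integers $N_a$ adding up to $N$ give $\binom{N-1}{e}$ points of $NS$. They lie in the interior of the dilate of $\Delta$ by $N$, and these interiors are disjoint.
\end{proof}

\begin{lem} \label{lem2.2}
For each $D$ there are $\kappa(D),\sigma(D)>0$ so that the following hold at any $D$-noncollapsed point $(q,t)$.
\begin{enumerate}
\item[(a)] If $r\le\min(\rho(q,t),\frac12\sqrt t)$ then $\vol B(q,t,r)\ge\kappa r^n$, and the injectivity radius at $q$ is at least $\kappa r$.
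\item[(b)] If $\Gamma(q,t,\rho(q,t))$ has rank at least $n-1$ then $\rho(q,t)\ge\sigma\sqrt t$.
\end{enumerate}
\end{lem}
\begin{proof}
Pass to $M_k$ with $k$ large, and rescale so that $t=1$. By (B1), $\Nash_{q,1}(\frac14)\ge-Y(D)$. Part (a) follows from (B2) and \cite{CGT}.

For (b), suppose that $\rho=\rho(q,1)$ is small. Put
\[
U=B(q,1,\rho/2)\times[1-\rho^2,1].
\]
On $B(q,1,\rho)$ the metrics $g(s)$, $s\in[1-\rho^2,1]$, are uniformly equivalent. So $U$ has spacetime volume at least $c(D)\rho^{n+2}$, and $d_s(q,y)\le C\rho$ for $(y,s)\in U$. We also have $\rho(y,s)\le K\rho$ on $U$, for some $K=K(n)$. Indeed, if $K$ is large and $\rho(y,s)>K\rho$ then the parabolic ball of radius $K\rho$ around $(y,s)$ contains the one of radius $2\rho$ around $(q,1)$. This would give $\rho(q,1)\ge2\rho$. Hence
\begin{equation} \label{2.5}
\iint_U\rho(y,s)^{-7/2}\,dV_{g(s)}\,ds\ge c(D)\,\rho^{n-3/2}.
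\end{equation}

Put $S=\Gamma(q,1,\rho)$ and $N=\lfloor1/(4\rho)\rfloor$, so that $NS\subset\Gamma(q,1,\frac14)$. Let $E$ be a maximal subset of $NS$ in which no two distinct elements differ by an element of $S$. Then $NS\subset E+S$, so Lemma \ref{lem2.1} gives $|E|\ge c\rho^{-(n-1)}$. The sets $\gamma U$, $\gamma\in E$, are disjoint. For $(y,s)\in U$ and $\gamma\in E$, (B2) and (B3) give
\[
W^s(\delta_{\gamma y},\nu_{q,1;s})\le d_s(y,q)+W^s(\delta_q,\nu_{q,1;s})+d_1(q,\gamma q)\le C\rho+\tfrac14<\tfrac12.
\]
Thus all of these sets lie in $P(q,1,\frac12)$. Summing (\ref{2.5}) over them and using (B5), we obtain $\rho^{-1/2}\le C(D)$.
\end{proof}

\subsection{Orbits and area} \label{subsec2.4}

\begin{lem} \label{lem2.3}
For each $D$ there is some $\eta_0(D)\in(0,1)$ so that the following hold at any $D$-regular point $(q,t)$.
\begin{enumerate}
\item[(a)] For $\eta\in(0,1)$, we have $|\Gamma(q,t,D\sqrt t)|\le C(D,\eta)\,|\Gamma(q,t,\eta\sqrt t)|$.
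\item[(b)] If $\gamma=(\gamma^1,\ldots,\gamma^n)$ lies in $S=\Gamma(q,t,\eta_0\sqrt t)$ then for each $j$,
\[
|\gamma^j|\,t^{(n-1)/2}\le C(D)\,A_j(t)\,|S|.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Take a maximal set of $\gamma\in\Gamma(q,t,D\sqrt t)$ for which the points $\gamma q$ are more than $\eta\sqrt t$ apart. The balls of radius $\frac12\eta\sqrt t$ around these points are disjoint. By Lemma \ref{lem2.2}.(a) and (B1), there are at most $C(D,\eta)$ of them. This gives (a).

Choose $\eta_0\le\frac14$ so that, with $r=\eta_0\sqrt t$, normal coordinates are $2$-biLipschitz on $B=B(q,t,2r)$. Let $\beta$ represent $\alpha_j$, and write its pullback as $d\phi$. Then $\phi(\gamma y)-\phi(y)=\gamma^j$. Both $B(q,t,r)$ and its image under $\gamma$ lie in $B$. If $\overline\phi$ is the average of $\phi$ over $B$ then the Poincar\'e inequality gives
\[
|\gamma^j|\vol B(q,t,r)\le2\int_B|\phi-\overline\phi|\le Cr\int_B|d\phi|.
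\]
The projection $B\to M$ has multiplicity at most $|\Gamma(q,t,4r)|$, which is at most $C(D)|S|$ by (a). Taking the infimum over $\beta$ gives (b).
\end{proof}

\subsection{A regular point with many nearby translates} \label{subsec2.5}

The volume bound in the next lemma, and the method of proof, are due to Guth \cite{Gu}. What we add is a choice of the first hypersurface that also controls the orbit.

\begin{lem} \label{lem2.4}
For each $t\in[0,T)$ and $r>0$ there is some $p\in\hM$ with
\[
\vol B(p,t,r)\ge cr^n\qquad\text{and}\qquad|\Gamma(p,t,r)|\ge c\,r^{n-1}/A_1(t).
\]
\end{lem}
\begin{proof}
Let $Z$ be a closed connected oriented Riemannian $e$-manifold. Suppose that $a_1,\ldots,a_e\in H^1(Z;\Z)$ have nonzero product and vanish on all loops of length at most $3r$. We show by induction on $e$ that some $r$-ball in $Z$ has volume at least $c_er^e$. This is clear when $e=1$.

For $e>1$, let $Y\subset Z$ be a cooriented hypersurface dual to $a_1$, whose volume is within $\delta$ of the infimum. The product $a_2\cdots a_e$ is nonzero on some component of $Y$. By induction, some intrinsic ball $B_Y(y,r/2)$ has volume at least $c_{e-1}(r/2)^{e-1}$.

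The class $a_1$ vanishes on $B_Z(y,r)$. So there is a locally constant integer-valued function on $B_Z(y,r)-Y$ that jumps by one across $Y$ in the positive direction. Being connected, $B_Y(y,r/2)$ lies in the boundary of a single superlevel set $\Omega$ of this function. For almost every $s\in(r/2,r)$, we can change the cycle $Y$ by the boundary of $\Omega\cap B_Z(y,s)$. This removes $B_Y(y,r/2)$ and adds only a part of $\partial B_Z(y,s)$. Hence
\[
\vol B_Y(y,r/2)\le\vol(\partial B_Z(y,s))+\delta.
\]
If $\delta$ is small then integration over $s$ gives $\vol B_Z(y,r)\ge c_er^e$.

We apply this with $Z=(M_k,g(t))$, $k>4r$, and $a_j=\alpha_j/k$. The condition on loops follows from (\ref{2.3}). By averaging $1$-forms over the deck group, the infimal volume of a hypersurface dual to $a_1$ is $k^{n-1}A_1(t)$. Let $\Sigma$ be a regular level set of a map $M\to\R/\Z$ in the class $\alpha_1$, with volume very close to $A_1(t)$. A corresponding level set of the lifted map $M_k\to\R/k\Z$ covers $\Sigma$ with degree $k^{n-1}$, so it can serve as $Y$.

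Let $p\in\hM$ be a lift of the resulting point $y$. It satisfies the volume bound. The map $B_Y(y,r/2)\to\Sigma$ is a local isometry, so one of its fibers has at least $cr^{n-1}/A_1(t)$ points. Their lifts to $B(p,t,r/2)$ differ by elements of $\Gamma(p,t,r)$.
\end{proof}

\begin{lem} \label{lem2.5}
There is some $D=D(n)$ so that if $0<2t_0<T$ then there is a $D$-regular point $(q,s)$, with $s\in[t_0,2t_0]$, such that
\[
|\Gamma(q,s,D\sqrt s)|\ge c\,s^{(n-1)/2}/A_1(2t_0).
\]
\end{lem}
\begin{proof}
Take $p$ from Lemma \ref{lem2.4}, with $t=2t_0$ and $r=\sqrt t$. Pass to $M_k$ with $k$ large, and rescale so that $t=1$. By (B1), $\Nash_{p,1}(\frac14)\ge-C$. Fix $\theta>0$ with $3\sqrt{2H_n\theta}<\frac12$. By (B4), for each $s\in[1-2\theta,1-\theta]$ the time-$s$ slice $P_s$ of $P(p,1,\frac12)$ contains a ball of volume at least $c$. By (B5), one of these slices contains a point $q$ with $\rho(q,s)\ge c$. The triangle inequality for $W^s$ gives $P_s\subset B(q,s,1)$. Hence $(q,s)$ is $D$-regular for some $D=D(n)$.

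For $\gamma\in\Gamma(p,1,1)$, (B3) gives $d_s(q,\gamma q)\le\frac12+1+\frac12$ in $M_k$. So some $\gamma'\in\gamma+k\Z^n$ moves a lift of $q$ by at most $2$. By (\ref{2.3}), both $\gamma$ and $\gamma'$ are bounded independently of $k$. Thus $\gamma'=\gamma$, and the lemma follows.
\end{proof}

\section{Collapsing limits} \label{sec3}

In this section we show that an orbit which is nearly dense in $n-1$ directions forces a universal bound on the geometry.

Consider a sequence $(M_i,g_i(\cdot),f_i)$ as in the introduction, along with times $t_i>0$. Distances, displacements and curvature radii will be measured at time $t_i$, in the metric $\overline g_i=t_i^{-1}g_i(t_i)$. Accordingly, we write $\Gamma_i(q,\eta)$ for $\Gamma(q,t_i,\eta\sqrt{t_i})$. We say that a sequence of points $q_i\in\hM_i$ is \emph{collapsing} if, for each $\eta>0$, the set $\Gamma_i(q_i,\eta)$ has rank at least $n-1$ when $i$ is large.

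\begin{prop} \label{prop3.1}
There is some $D_0=D_0(n)$ with the following property. Suppose that $\{q_i\}$ is collapsing and that the points $(q_i,t_i)$ are $D$-regular for some fixed $D$. Then after passing to a subsequence, the following hold.
\begin{enumerate}
\item[(i)] Any sequence at bounded distance from $\{q_i\}$ is collapsing.
\item[(ii)] The spaces $(\hM_i,\overline g_i,q_i,\Z^n)$ converge smoothly and equivariantly to a complete pointed manifold $(X,q)$ with a closed abelian group $G$ of isometries. Either $X=\R^n$ is flat and $G$ is transitive, or
\begin{equation} \label{3.1}
X=\big(\R\times\R^{n-1},\ dr^2+h_{ab}(r)\,dz^adz^b\big).
\end{equation}
In the second case $G$ acts by translations in the coordinates $(r,z)$, and its identity component is $G^0=\{0\}\times\R^{n-1}$.
\item[(iii)] For each $L<\infty$, if $i$ is large then all points within distance $L$ of $q_i$ are $D_0$-regular at time $t_i$.
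\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Bounded curvature at bounded distance.}
Fix $L$. All points of $B(q_i,L)$ are $(D+L)$-noncollapsed. Put $\sigma=\min(\sigma(D+L),D^{-1})$. Let $y_i,y_i'\in B(q_i,L)$ satisfy $d(y_i,y_i')\le\sigma/4$. Suppose that $\{y_i\}$ is collapsing, with $\rho(y_i)\ge\sigma$ for large $i$. We show that $\{y_i'\}$ has the same two properties.

Given $\eta>0$, the curvature bound implies that an $\eta$-separated subset of $B(y_i,\sigma/2)$ has at most $N=N(\eta,\sigma)$ points. If $\ell_\gamma(y_i)<\sigma/(4N)$ then the images of $y_i'$ under $0,\gamma,\ldots,N\gamma$ all lie in this ball. So a nonzero multiple of $\gamma$ lies in $\Gamma_i(y_i',\eta)$. It follows that $\{y_i'\}$ is collapsing. From the definition of $\rho$ we have $\rho(y_i')\ge\sigma/2$, and then Lemma \ref{lem2.2}.(b) gives $\rho(y_i')\ge\sigma$ for large $i$.

Any sequence in $B(q_i,L)$ can be reached from $\{q_i\}$ in a fixed number of such steps. This proves (i), and shows that $\rho\ge\sigma$ on $B(q_i,L)$ for large $i$.

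\smallskip
\emph{Step 2: The limit.}
By Step 1, Lemma \ref{lem2.2}.(a) and Shi's estimates, a subsequence converges smoothly to a complete oriented manifold $(X,q)$. By \cite[Section 3]{FY}, we can assume that the deck groups converge to a closed abelian group $G$ of isometries, and that $(M_i,\overline g_i)$ converges to $X/G$ in the pointed Gromov-Hausdorff topology. Thus each element of $G$ is a limit of deck transformations, and each sequence of deck transformations with bounded displacement at $q_i$ subconverges to an element of $G$. The Lie group $G$ acts properly and preserves orientation.

Let $U_\eta$ be the compact set of elements of $G$ that move $q$ by at most $\eta$.

\begin{claim} \label{claim3.2}
If $U_\eta$ lies in a closed subgroup of $G$ isomorphic to $\R^a\times K$, with $K$ compact, then $S_i=\Gamma_i(q_i,\eta)$ has rank at most $a$ for large $i$.
\end{claim}
\begin{proof}
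The set of $N$-fold products of elements of $U_\eta$ is covered by $CN^a$ translates of $U_{\eta/2}$, where $C$ is independent of $N$. So for fixed $N$ and large $i$, the set $NS_i$ is covered by $CN^a$ translates of $S_i$. Taking $N$ large, the claim follows from Lemma \ref{lem2.1}.
\end{proof}

The subgroup of $G$ generated by $G^0$ and the stabilizer of $q$ is open and has finitely many components. It is therefore of the form $\R^a\times K$, and by properness it contains $U_\eta$ for small $\eta$. By Claim \ref{claim3.2}, $a\ge n-1$. The subgroup $\R^a$ acts freely and properly. If $a=n$ then it acts transitively, and $X$ is flat $\R^n$.

Suppose that $a=n-1$. Then $X/\R^{n-1}$ is a circle or a line. If it is a circle then $G$ itself has the form $\R^{n-1}\times K'$, with $K'$ compact, and the diameters of $(M_i,\overline g_i)$ are bounded. But then $\Gamma_i(q_i,\eta)$ generates $\Z^n$ for some fixed $\eta$, which contradicts Claim \ref{claim3.2}.

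So $X/\R^{n-1}$ is a line, and the geodesics orthogonal to the orbits give the coordinates (\ref{3.1}). An isometry that commutes with $\R^{n-1}$ has the form $(r,z)\mapsto(\pm r+r_0,z+z_0)$. The sign is positive if it preserves orientation. This proves (ii).

\smallskip
\emph{Step 3: The universal bound.}
For the metric (\ref{3.1}), put $\Theta=\frac12h^{-1}h'$ and $H=\Tr\Theta$. By (\ref{2.1}), the scalar curvature satisfies
\begin{equation} \label{3.2}
-2H'-H^2-|\Theta|^2=R\ge-\frac n2.
\end{equation}
A function on all of $\R$ with $2H'\le\frac n2-H^2$ must satisfy $|H|\le\sqrt{n/2}$, as otherwise it would blow up in one direction or the other. Integrating (\ref{3.2}) now gives $\int_r^{r+1}|\Theta|^2\le C(n)$. Hence $h(r')\le C(n)h(r)$ whenever $|r-r'|\le1$.

It follows that every unit ball in $X$ has volume at least $2/D_1$, for some $D_1=D_1(n)$. The same is true if $X=\R^n$. So for large $i$, all points of $B(q_i,L)$ are $D_1$-noncollapsed. By Step 1 and Lemma \ref{lem2.2}.(b), they have $\rho\ge\sigma(D_1)$. This proves (iii).
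\end{proof}

From now on we fix $D_0$, taking it to be at least as large as the constant in Lemma \ref{lem2.5}. We put $\eta_0=\eta_0(D_0)$.

\section{The dichotomy} \label{sec4}

In this section we prove the following statement. Its case $m=n$ is Theorem \ref{thm1.1}. We write $e_1,\ldots,e_n$ for the standard basis of $\Z^n$, and we put $L_\gamma(t)=\max_M\ell_\gamma(\cdot,t)$.

\begin{thm} \label{thm4.1}
For each $b<\infty$ there is some $\epsilon=\epsilon(n,b)>0$ with the following property. Let $3\le m\le n$ and $0<2t_0<T$. Suppose that
\begin{equation} \label{4.1}
\begin{aligned}
A_j(t_0)&\le\epsilon t_0&&\text{for }j\le m,\\
L_{e_j}(t)&\le b&&\text{for }j>m\text{ and }t\in[t_0,2t_0].
\end{aligned}
\end{equation}
Then alternative (i) of Theorem \ref{thm1.1} holds.
\end{thm}

Subsection \ref{subsec4.1} produces one time slice with a curvature bound and $n-1$ short deck transformations. In Subsection \ref{subsec4.2} we show that these properties persist. In Subsection \ref{subsec4.3} we deduce convergence.

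\subsection{One good time slice} \label{subsec4.1}

\begin{prop} \label{prop4.2}
For each $\eta>0$, if (\ref{4.1}) holds with $\epsilon=\epsilon(n,b,\eta)$ small enough then there is some $t_1\in[t_0,2t_0]$ so that
\begin{enumerate}
\item[(a)] all points are $D_0$-regular at time $t_1$, and
\item[(b)] there are $n-1$ linearly independent $\gamma\in\Z^n$ with $L_\gamma(t_1)\le\eta\sqrt{t_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
If not then there is a sequence of counterexamples, with $m$ fixed and $\epsilon_i\to0$. Let $(p_i,t_i)$ be the points given by Lemma \ref{lem2.5}. We use the conventions of Section \ref{sec3}. Since $A_1\ge1$, we have $t_i\to\infty$. By (\ref{2.4}), $A_j(t)\le C\epsilon_it$ for $j\le m$ and $t\in[t_0,2t_0]$.

Let $\pi:\Z^n\to\Z^m$ be the projection onto the first $m$ coordinates. By (\ref{2.3}), the elements of $\Gamma_i(q,\eta_0)$ have norm at most $\sqrt{t_i}$. So each fiber of $\pi$ contains at most $Ct_i^{(n-m)/2}$ of them.

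Call $q\in\hM_i$ \emph{good} if $(q,t_i)$ is $D_0$-regular and $\Gamma_i(q,\eta_0)\not\subset\ker\pi$. By Lemmas \ref{lem2.5} and \ref{lem2.3}.(a), $|\Gamma_i(p_i,\eta_0)|\ge c\,\epsilon_i^{-1}t_i^{(n-3)/2}$. As $m\ge3$, the point $p_i$ is good for large $i$.

Let $\{q_i\}$ be any sequence of good points, and let $w_i$ be the maximum of $|\pi(\gamma)|$ over $\gamma\in\Gamma_i(q_i,\eta_0)$. Then $1\le w_i\le\sqrt{t_i}$. For fixed $\lambda\in(0,\eta_0]$, the two parts of Lemma \ref{lem2.3} give
\[
|\Gamma_i(q_i,\lambda)|\ge c(\lambda)\,\epsilon_i^{-1}\,w_i\,t_i^{(n-3)/2}.
\]
Using $m\ge3$ again, we obtain
\begin{equation} \label{4.2}
\lim_{i\to\infty}\frac{|\Gamma_i(q_i,\lambda)|}{w_i^{m-2}\,t_i^{(n-m)/2}}=\infty.
\end{equation}

\begin{claim} \label{claim4.3}
Any sequence of good points is collapsing. For large $i$, all points of $\hM_i$ are good.
\end{claim}
\begin{proof}
A subspace of $\R^m$ of dimension $m-2$ contains at most $Cw_i^{m-2}$ integer points of norm at most $w_i$. So by (\ref{4.2}), $\pi(\Gamma_i(q_i,\lambda))$ has rank at least $m-1$ for large $i$. By (\ref{4.1}), $\Gamma_i(q_i,\lambda)$ also contains $e_{m+1},\ldots,e_n$ for large $i$. Hence $\{q_i\}$ is collapsing.

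Suppose that the second assertion fails for infinitely many $i$. Since $\hM_i$ is connected and $p_i$ is good, we can find good points $q_i$ within distance one of points $q_i'$ that are not good. By Proposition \ref{prop3.1}, along a subsequence $(q_i',t_i)$ is $D_0$-regular and $\Gamma_i(q_i',\eta_0)$ has rank at least $n-1>n-m$. So $q_i'$ is good, which is a contradiction.
\end{proof}

Thus (a) holds for large $i$, and we turn to (b). If $\delta_i=\diam(M_i,\overline g_i)$ then $\Z^n$ is generated by $\Gamma_i(p_i,3\delta_i)$, whose elements have displacement at most $5\delta_i$ everywhere. So we can assume that $\delta_i\ge\delta>0$. Then for any choice of basepoints, the limit in Proposition \ref{prop3.1} has the form (\ref{3.1}), and $X/G$ is a line or a circle of length at least $2\delta$. In particular, the elements of $G-G^0$ have displacement at least $2\delta$.

Fix $\lambda=\frac12\min(\eta_0,\delta)$. For large $i$ and all $q\in\hM_i$,
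\begin{enumerate}
\item[(1)] $\Gamma_i(q,\lambda)$ has rank exactly $n-1$, and
\item[(2)] $\Gamma_i(q,2\lambda)$ lies in the group generated by $\Gamma_i(q,\lambda/2)$.
\end{enumerate}
It suffices to check these along a convergent sequence of pointed spaces. Statement (1) follows from Claims \ref{claim3.2} and \ref{claim4.3}. For (2), elements $\gamma_i\in\Gamma_i(q_i,2\lambda)$ subconverge to an element of $G^0$. This is a finite product of elements close to the identity. We approximate the factors by deck transformations, whose sum differs from $\gamma_i$ by an element that tends to the identity.

If $d(q,q')\le\lambda/4$ then $\Gamma_i(q,\lambda/2)\subset\Gamma_i(q',\lambda)\subset\Gamma_i(q,2\lambda)$. So by (2), the group $\Lambda_i$ generated by $\Gamma_i(q,\lambda)$ does not depend on $q$. It has rank $n-1$ and contains $\ker\pi$. Hence $\Lambda_i=\Lambda_i'\oplus\ker\pi$, where $\Lambda_i'\subset\Z^m$ has rank $m-1$. Choose a Minkowski-reduced basis of $\Lambda_i'$ for the Euclidean norm. Since its elements have norm at least one, the coordinates of any $\gamma\in\Lambda_i'$ in this basis are bounded by $C|\gamma|$.

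Let $v_i$ be one of the basis vectors, and let $q_i$ be a point where $\ell_{v_i}$ is maximal. We will show that $\ell_{v_i}(q_i)\to0$. It is enough to do so along a subsequence of any given subsequence, so we assume that the spaces converge as in Proposition \ref{prop3.1}.

Put $S_i=\Gamma_i(q_i,\lambda)$. Let $\|\cdot\|_i$ be the norm on $\Lambda_i\otimes\R$ whose unit ball is the convex hull of $S_i$. The set $S_i$ is covered by at most $Cw_i^{m-2}t_i^{(n-m)/2}$ lines parallel to $v_i$. By (\ref{4.2}), one of these lines contains a number of points of $S_i$ that tends to infinity. Therefore
\begin{equation} \label{4.3}
\lim_{i\to\infty}\|v_i\|_i=0.
\end{equation}

To pass from this norm to the displacement, we identify $\Lambda_i\otimes\R$ with $\R^{n-1}$ using John's theorem. We can then assume that $\|\cdot\|_i$ converges to a norm $\|\cdot\|$. If deck transformations $\gamma_i$ converge to $\xi\in G^0$ then, as in the proof of (2), $\gamma_i$ is a sum of boundedly many elements of $S_i$. So $\gamma_i$ is bounded in $\R^{n-1}$. If $\xi$ moves $q$ by less than $\lambda/N$ then $\|\gamma_i\|_i\le1/N$ for large $i$. By a diagonal argument over a countable dense subset of $G^0$, we can thus assume that $\gamma_i$ always converges in $\R^{n-1}$, to a vector $\Phi(\xi)$ that depends only on $\xi$.

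The map $\Phi:G^0\to\R^{n-1}$ is a continuous homomorphism, so it is linear. Its image contains all limits of elements of $S_i$, and these span $\R^{n-1}$. Hence $\Phi$ is an isomorphism.

Choose $N$ so that each $\xi\in G^0$ with $\|\Phi(\xi)\|\le n$ is a product of $N-1$ elements that move $q$ by less than $\lambda$. Then for large $i$,
\begin{equation} \label{4.4}
\gamma\in(N+1)S_i\ \text{ and }\ \|\gamma\|_i\le n\quad\Longrightarrow\quad\gamma\in NS_i.
\end{equation}
Indeed, counterexamples would subconverge to such a $\xi$. They would then be sums of $N-1$ elements of $S_i$ and a remainder that tends to the identity.

Write $v_i$ as a sum of elements of $S_i$. Steinitz's lemma \cite{GS} says that vectors in the unit ball of an $(n-1)$-dimensional normed space, with sum zero, can be ordered so that all partial sums have norm at most $n-1$. We apply it to the summands together with $-v_i$, and then delete $-v_i$. This orders the summands so that all partial sums have norm at most $n$. By (\ref{4.4}) and induction, all of the partial sums lie in $NS_i$. In particular $v_i\in NS_i$, so $v_i$ subconverges to some $\xi\in G^0$. By (\ref{4.3}), $\Phi(\xi)=0$. Hence $\xi$ is the identity and $\ell_{v_i}(q_i)\to0$.

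Thus for large $i$, the basis of $\Lambda_i'$ together with $e_{m+1},\ldots,e_n$ satisfies (b). This is a contradiction.
\end{proof}

\subsection{Persistence} \label{subsec4.2}

The next lemma is a counterpart, at the maximum of the displacement, of Hamilton's estimate for stable closed geodesics \cite[Section 12]{Ha}.

\begin{lem} \label{lem4.4}
There is some $\eta_1=\eta_1(n)>0$ with the following property. Suppose that all points are $2D_0$-regular at all times in $[t_1,t_2]$, and that $L_\gamma(t_1)\le\eta_1\sqrt{t_1}$. Then $L_\gamma(t)\le2L_\gamma(t_1)$ for all $t\in[t_1,t_2]$.
\end{lem}
\begin{proof}
We can assume that $\gamma\ne0$. Consider a time $t$ at which $L_\gamma(t)\le2\eta_1\sqrt t$. We have $|\rem|\le K=4D_0^2/t$. If $\eta_1$ is small then $KL_\gamma^2\le\frac12$ and, by Lemma \ref{lem2.2}.(a), $L_\gamma$ is less than the injectivity radius of $\hM$. So $\ell_\gamma$ is smooth.

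Let $q$ be a maximum point, and let $\zeta:[0,\ell]\to\hM$ be the unit speed minimizing geodesic from $q$ to $\gamma q$. The first variation formula gives $d\gamma(\zeta'(0))=\zeta'(\ell)$. Let $E$ be a parallel unit normal field along $\zeta$. Let $J$ be the normal Jacobi field with $J(0)=E(0)$ and $J(\ell)=d\gamma(E(0))$. Put $y=\|J'\|_{L^2}$, so that $|J-E|\le\sqrt\ell\,y$. The second variation formula gives
\begin{align*}
0&\ge\nabla^2\ell_\gamma(E(0),E(0))=y^2-\int_0^\ell\rem(J,\zeta',\zeta',J)\\
&\ge y^2-K\ell\big(2\sqrt\ell\,y+\ell y^2\big)-\int_0^\ell\rem(E,\zeta',\zeta',E)\\
&\ge-2K^2\ell^3-\int_0^\ell\rem(E,\zeta',\zeta',E).
\end{align*}
Summing over an orthonormal set of such fields $E$, we obtain
\[
\frac{\partial\ell_\gamma}{\partial t}(q,t)=-\int_0^\ell\ric(\zeta',\zeta')\le2(n-1)K^2\ell^3.
\]
Hence $\frac{d}{dt}L_\gamma\le Ct^{-2}L_\gamma^3$, in the sense of forward difference quotients. As long as $L_\gamma(t)\le2\eta_1\sqrt t$, it follows that
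\[
L_\gamma(t)^{-2}\ge L_\gamma(t_1)^{-2}-2C/t_1\ge(1-2C\eta_1^2)\,L_\gamma(t_1)^{-2}.
\]
If $2C\eta_1^2\le\frac12$ then the lemma follows by continuity.
\end{proof}

\begin{prop} \label{prop4.5}
If the conclusion of Proposition \ref{prop4.2} holds with $\eta=\eta(n)$ small enough then $T=\infty$, and all points are $D_0$-regular at all times $t\ge t_1$. Furthermore, there are $n-1$ linearly independent $\gamma\in\Z^n$ for which $L_\gamma(t)$ is bounded in $t$.
\end{prop}
\begin{proof}
By Proposition \ref{prop3.1}.(iii), there is some $\eta_2=\eta_2(n)>0$ so that a $2D_0$-regular point $(q,t)$ is $D_0$-regular whenever $\Gamma(q,t,\eta_2\sqrt t)$ has rank at least $n-1$. Take $\eta=\min(\eta_1,\eta_2/2)$.

Suppose that all points are $D_0$-regular on $[t_1,t]$. The definition of $\rho$ bounds the curvature by $D_0^2/t$ for a further time $t/D_0^2$, as long as the flow exists. So for some $\theta=\theta(n)>0$ we have $(1+\theta)t<T$, and all points are $2D_0$-regular on $[t_1,(1+\theta)t]$. On this interval, Lemma \ref{lem4.4} gives $L_\gamma\le2\eta\sqrt{t_1}$ for each of the $n-1$ given elements $\gamma$. Hence all points are $D_0$-regular there. The proposition follows by iteration.
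\end{proof}

\subsection{Convergence} \label{subsec4.3}

We now finish the proof of Theorem \ref{thm4.1}. Choose $\epsilon$ so that Propositions \ref{prop4.2} and \ref{prop4.5} apply. In this subsection, constants may depend on the flow but not on $t$.

Recall the map $x$ from Subsection \ref{subsec2.1}. Its Hessian satisfies the Lichnerowicz heat equation, so
\[
\Box|\nabla^2x|^2\le-2|\nabla^3x|^2+C|\rem|\,|\nabla^2x|^2.
\]
Since $|\rem|\le D_0^2/t$, equation (\ref{2.2}) shows that for large $C_1$, the function $\psi=t|\nabla^2x|^2+C_1|\nabla x|^2$ on $M\times[t_1,\infty)$ satisfies
\begin{equation} \label{4.5}
\Box\psi\le-2t|\nabla^3x|^2.
\end{equation}
In particular, $\psi$ is bounded and $|\nabla^2x|=O(t^{-1/2})$.

\begin{lem} \label{lem4.6}
Suppose that $L_\gamma(t)$ is bounded in $t$ for $e$ linearly independent elements $\gamma$. Then for large $t$, at each point $dx$ has $e$ singular values that are at least $c$.
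\end{lem}
\begin{proof}
Write $\gamma q=\exp_q(\xi_\gamma)$, with $|\xi_\gamma|\le C$. Then
\[
\gamma=x(\gamma q,t)-x(q,t)=dx(\xi_\gamma)+O(t^{-1/2}).
\]
So the composition of $dx$ with a bounded linear map $\R^e\to T_q\hM$ is close to a fixed injective map.
\end{proof}

\begin{lem} \label{lem4.7}
We have $\diam(M,g(t))=O(t^{1/4})$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem4.6} with $e=n-1$, and use an orthonormal frame of singular vectors of $dx$. The Ricci identity gives $|R_{ijkl}|\le C|\nabla^3x|$ for $l\le n-1$. By antisymmetry in $k$ and $l$, this bounds all components of the curvature. So (\ref{4.5}) gives $\Box\psi\le-ct|\rem|^2$ for large $t$. For any $K>0$,
\begin{align*}
\frac{d}{dt}\int_Me^{K\psi}\,dV&\le\int_M\big(-cKt|\rem|^2+C|\rem|\big)\,e^{K\psi}\,dV\\
&\le\frac{C^2}{4cKt}\int_Me^{K\psi}\,dV.
\end{align*}
Taking $K$ large gives $V(t)=O(t^{1/4})$. The curvature of $(M,g(t))$ is bounded, and its injectivity radius is bounded below by (\ref{2.3}) and Lemma \ref{lem2.2}.(a). Hence $\diam(M,g(t))\le CV(t)$.
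\end{proof}

At any time, $\Z^n$ is generated by elements with $L_\gamma\le5\diam(M)$. By Lemma \ref{lem4.7}, at a sufficiently late time these elements satisfy the hypothesis of Lemma \ref{lem4.4}, so their displacements stay bounded. We can now apply Lemma \ref{lem4.6} with $e=n$. For large $t$, the map $M\to T^n$ induced by $x(\cdot,t)$ is a covering. It is surjective on $\pi_1$, so it is a diffeomorphism, and it is uniformly biLipschitz.

Thus $(M,g(t))$ has bounded diameter and its injectivity radius is bounded below. By Shi's estimates, the curvature and all of its derivatives tend to zero. Along a sequence of times, and after pulling back by diffeomorphisms, $g(t)$ converges smoothly to a flat metric. By \cite[Theorem 3.7]{GIK}, a Ricci flow on a torus that starts sufficiently close to a given flat metric converges exponentially fast to a flat metric. This proves Theorem \ref{thm4.1}, and hence Theorem \ref{thm1.1}. \qed

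\section{Warped products} \label{sec5}

In this section we deduce Theorem \ref{thm1.5} from Theorem \ref{thm4.1}. Subsection \ref{subsec5.1} gives a gradient bound with a constant strictly less than the usual one. This gain is what makes the area growth sublinear in Subsection \ref{subsec5.2}.

\subsection{A gradient bound} \label{subsec5.1}

The Ricci flow preserves the form (\ref{1.2}). After pulling back by the time-dependent diffeomorphisms of $T^3$ generated by $-\nabla\sum_au_a$, it becomes
\begin{equation} \label{5.1}
\frac{\partial h}{\partial t}=-2\ric+2P,\qquad\frac{\partial u}{\partial t}=\triangle u,\qquad P=\sum_adu_a\otimes du_a.
\end{equation}
In this section, curvatures and derivatives refer to $h(t)$. Put $p=\Tr P=|\nabla u|^2$ and $Q=R-p$. From \cite{Li,Mu},
\begin{align}
\Box p&=-2|\nabla^2u|^2-2|P|^2, \label{5.2}\\
\Box Q&=2|\ric-P|^2+2|\triangle u|^2\ge\tfrac23Q^2. \notag
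\end{align}
By the maximum principle, $u$ is uniformly bounded and $Q\ge-\frac{3}{2t}$.

\begin{lem} \label{lem5.1}
Under the assumptions of Theorem \ref{thm1.5}, there is some $\delta>0$ so that $tp\le\frac12-2\delta$ for all $t$.
\end{lem}
\begin{proof}
If $k=0$ then $p=0$. If $k=1$, choose $\mu>0$ so that $\mu e^{2u}\le\frac12$ at time zero, and put $F=tp+\mu e^{2u}$. Since $|P|=p$, equation (\ref{5.2}) gives
\[
\Box F\le p-2tp^2-4\mu e^{2u}p\le p\,(1-2F).
\]
So $F\le\frac12$ for all time. As $u$ is bounded below, the lemma follows in this case.

If $k\ge2$, let $u_0\in\R^k$ be the center of the ball in the hypothesis. Then $\Box\big(tp+\frac12|u-u_0|^2\big)\le0$, so $tp\le\frac12\max|u(\cdot,0)-u_0|^2<\frac12$.
\end{proof}

\subsection{Areas of tori} \label{subsec5.2}

For $j\in\{1,2,3\}$, let $a_j(t)$ be the infimal $h(t)$-area of a map $T^2\to T^3$ that is homotopic to the $j$-th coordinate torus. The next lemma adapts Hamilton's computation for minimal tori \cite[Section 12]{Ha}.

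\begin{lem} \label{lem5.2}
We have $a_j(t)=O(t^{1-\delta})$.
\end{lem}
\begin{proof}
The function $a_j$ is locally Lipschitz. By \cite{SY}, at each time the infimum is attained by a branched minimal immersion of a torus $\Sigma$. Let $K$ be the ambient sectional curvature of its tangent planes. The Gauss equation and the Gauss-Bonnet theorem give $\int_\Sigma K\ge0$; branch points only increase the integral. In dimension three, $\Tr_\Sigma\ric=\frac12R+K$. Using $\Sigma$ as a competitor at later times, (\ref{5.1}) and Lemma \ref{lem5.1} give
\begin{align*}
\frac{da_j}{dt}&\le\int_\Sigma\big(-\tfrac12R-K+\Tr_\Sigma P\big)\le\int_\Sigma\big(-\tfrac12Q+\tfrac12p\big)\\
&\le\Big(\frac34+\frac14-\delta\Big)\frac{a_j}{t},
\end{align*}
in the sense of forward difference quotients. Integration proves the lemma.
\end{proof}

Let $f$ be the identity map of $T^3\times T^k$, and rescale the flow so that $f$ is $1$-Lipschitz at time zero. The cycle $\Sigma\times T^k$ is dual to $\pm\alpha_j$. Since $u$ is bounded, $A_j(t)\le Ca_j(t)=o(t)$ for $j\le3$. For the same reason, $L_{e_j}(t)$ is bounded in $t$ for $j>3$. Hence (\ref{4.1}) holds with $m=3$ when $t_0$ is large. Theorem \ref{thm1.5} now follows from Theorem \ref{thm4.1}. \qed

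\begin{thebibliography}{Bam20b}

\bibitem[Bam18]{B0} R. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: introduction}, Geom. Topol. 22 (2018), 757--774.

\bibitem[Bam20a]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bam20b]{B2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[CGT82]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Diff. Geom. 17 (1982), 15--53.

\bibitem[CIJ90]{CIJ} M. Carfora, J. Isenberg and M. Jackson, \emph{Convergence of the Ricci flow for metrics with indefinite Ricci curvature}, J. Diff. Geom. 31 (1990), 249--263.

\bibitem[FY92]{FY} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.

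\bibitem[GIK02]{GIK} C. Guenther, J. Isenberg and D. Knopf, \emph{Stability of the Ricci flow at Ricci-flat metrics}, Comm. Anal. Geom. 10 (2002), 741--777.

\bibitem[GS80]{GS} V. Grinberg and S. Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980), 125--126.

\bibitem[Gut10]{Gu} L. Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. 19 (2010), 1688--1692.

\bibitem[Ham88]{Ha0} R. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. 71 (1988), 237--262.

\bibitem[Ham95]{Ha} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press (1995), 7--136.

\bibitem[IK03]{IK} T. Ilmanen and D. Knopf, \emph{A lower bound for the diameter of solutions to the Ricci flow with nonzero $H^1(M^n;\R)$}, Math. Res. Lett. 10 (2003), 161--168.

\bibitem[Lis08]{Li} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008), 1007--1048.

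\bibitem[Lot10]{L} J. Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. 85 (2010), 485--534.

\bibitem[Lot26]{L2} J. Lott, \emph{Under Ricci flow, a 3-torus goes flat}, arXiv:2608.30027.

\bibitem[LS14]{LS} J. Lott and N. Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. 89 (2014), 1--32.

\bibitem[MR10]{MR} M. Matolcsi and I. Ruzsa, \emph{Sumsets and the convex hull}, in Additive Number Theory, Springer (2010), 221--227.

\bibitem[M\"ul12]{Mu} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.

\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979), 127--142.

\end{thebibliography}
\end{document}
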